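# Rellich's conjecture in solvable homogeneous three-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given a smooth Jordan curve in a simply connected solvable three-dimensional Lie group with a left invariant metric, we prove that it spans two discs of constant mean curvature $H$, for every $H$ in an explicit interval whose left endpoint is half the Cheeger constant. This establishes Rellich's conjecture in $\mathbb H^3$, $\mathbb H^2\times\mathbb R$, $\widetilde{SL}_2(\mathbb R)$, Nil and Sol.

## 1. Introduction

A circle of radius $R$ in Euclidean space bounds two spherical caps of mean curvature $H$ whenever $0<HR<1$. Rellich conjectured that, in the same way, every Jordan curve spans two discs of constant mean curvature $H$ for all small $H>0$. The "small" disc is a local minimizer of the energy, and was constructed by Hildebrandt [10], Wente [25] and Steffen [19], among others. The "large" one was found in the 1980s by Brezis and Coron [1], Struwe [21], [22] and Steffen [20].

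In a Riemannian manifold, small solutions have been understood since the work of Hildebrandt and Kaul [11] and of Gulliver [8]. Much less is known about large ones. Toda [24] studied existence and nonexistence for the Dirichlet problem, whose solutions need not be conformal. Coskunuzer [4] obtained two embedded discs for curves on the boundary of an $H$-convex manifold, but once the curve is oriented their mean curvatures are $H$ and $-H$. The min-max theories of Cheng and Zhou [3] and of Gao and Zhu [7] concern spheres and free boundaries, and without curvature assumptions they reach almost every value of the mean curvature. We know of no proof of Rellich's statement for the Plateau problem even in hyperbolic space.

Here we prove it in the following spaces. Let $A$ be a real $2\times2$ matrix with $\operatorname{tr}A\ge0$, and let $X=\mathbb R^2\rtimes_A\mathbb R$ be the space $\mathbb R^2\times\mathbb R$ with the product and the left invariant metric
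$$
(x,z)(x',z')=(x+e^{zA}x',z+z'),\qquad |e^{-zA}dx|^2+dz^2 .
$$
Every simply connected solvable metric Lie group of dimension three has this form, and so do, up to isometry, the six Thurston geometries diffeomorphic to $\mathbb R^3$ (see [15]). For instance, $A=\mathrm{Id}$ gives $\mathbb H^3$. The number
$$
H_X=\tfrac12\operatorname{tr}A
$$
is half the Cheeger constant of $X$. Spheres of mean curvature $H\ge0$ exist exactly when $H>H_X$ [14].

Let $\Gamma\subset X$ be a smooth oriented Jordan curve and let $D$ be the unit disc. An *$H$-disc* is a smooth map $u\colon\overline D\to X$ such that
$$
\begin{cases}
\Delta u=2H\,u_1\wedge u_2,\qquad |u_1|^2-|u_2|^2=\langle u_1,u_2\rangle=0\quad\text{in }D,\\
u|_{\partial D}\text{ is an orientation preserving parametrization of }\Gamma .
\end{cases}\tag{1.1}
$$
Here $u_1,u_2$ are the partial derivatives, $\Delta u$ is the tension field and $\wedge$ is the vector product of $X$. As in the Euclidean theory, branch points are allowed. Two $H$-discs are *distinct* if neither is a reparametrization of the other.

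Let $a_\Gamma$ be the infimum of the areas of the discs spanning $\Gamma$. For $H>H_X$ put
$$
a(H)=\frac{2\pi}{H_X^2}\Big(\frac{H}{H_X}\operatorname{artanh}\frac{H_X}{H}-1\Big),
\qquad\text{with}\quad a(H)=\frac{2\pi}{3H^2}\ \text{ if }H_X=0 .
$$

**Theorem 1.1.** *If $H>H_X$ and $a_\Gamma<a(H)$, then $\Gamma$ spans two distinct $H$-discs. In particular, for every $\Gamma$ there is $H^*>H_X$ such that this holds for all $H\in(H_X,H^*)$.*

**Theorem 1.2.** *Let $\Gamma$ lie in a closed ball of radius $R$ of $\mathbb H^3$. If $1<H<\coth R$, then $\Gamma$ spans two distinct $H$-discs.*

The last assertion of Theorem 1.1 holds because $a(H)\to\infty$ as $H\downarrow H_X$. The endpoint $H_X$ cannot be included, whatever $X$ is (Example 4.4). The range in Theorem 1.2 is exactly the one in which a circle of radius $R$ bounds two spherical caps. We do not treat $\mathbb S^3$, $\mathbb S^2\times\mathbb R$, or the metrics on $\widetilde{SL}_2(\mathbb R)$ with three-dimensional isometry group.

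The Euclidean proofs rely on the volume being a cubic polynomial in $u$. This bounds Palais–Smale sequences and identifies the level at which compactness fails. In $X$ there is no such structure, the target is not compact, and the Ricci curvature may be very negative compared with $H^2$. Our substitute is the observation that, for fixed $z$, the whole energy is quadratic in $x$. It has three consequences:

- Concentration costs at least the vertical Dirichlet integral of a bubble.
- The same bubble lies on an explicit path that can be used to estimate the mountain pass level.
- Together with the Gauss–Bonnet formula, it bounds the area of an $H$-disc by its energy as soon as $H>H_X$.

We use the approximation of Sacks and Uhlenbeck [18] and Struwe's monotonicity method [23], followed by an a priori bound, as in [3]. The blow up may produce a bubble of curvature $\lambda H$ with $\lambda<1$. We handle this as Caldiroli and Musina [2] do in $\mathbb R^3$, by testing the equation with a dilation and comparing levels, so that no energy identity is needed. Dilations of Nil are used for another purpose in [6]. The gluing in Section 2.3 is of the kind introduced in [1] and [12].

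## 2. The variational framework

We first define the energy and prove an isoperimetric inequality. Then we reduce both theorems to a single statement about potential wells, and we estimate the mountain pass level.

### 2.1. Notation and an isoperimetric inequality

Fix a regular $2\pi$-periodic parametrization $\gamma$ of $\Gamma$. For $\alpha>1$ let $\mathcal C_\alpha$ be the set of maps $u=(x,z)\in W^{1,2\alpha}(D,\mathbb R^3)$ with $u(e^{i\theta})=\gamma(\varphi_u(\theta))$, where $\varphi_u$ is continuous, nondecreasing, and fixes $0,\frac{2\pi}3,\frac{4\pi}3,2\pi$. Put $\mathcal C=\mathcal C_1=\bigcup_{\alpha>1}\mathcal C_\alpha$. Sums of maps and function space norms refer to the coordinates $(x,z)$, while $|\nabla u|$ refers to the metric of $X$.

Let $J(z)=e^{-2H_Xz}$ and $\Phi(z)=\int_0^zJ$. The volume form is $d\Theta$, where $\Theta=\Phi(z)\,dx_1\wedge dx_2$. We set
$$
\mathcal D(u)=\frac12\int|\nabla u|^2,\qquad \mathcal A(u)=\int|u_1\wedge u_2|,\qquad \mathcal V(u)=\int u^*\Theta,\qquad \mathcal Z(u)=\frac12\int|\nabla z|^2 .
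$$
The energy $\mathcal E_h=\mathcal D+2h\mathcal V$ can be written as
$$
\mathcal E_h(u)=\mathcal Z(u)+\int\Big(\frac12|e^{-zA}\nabla x|^2+2h\,\Phi(z)\det\nabla x\Big).\tag{2.1}
$$
Replacing $\Theta$ by another primitive changes $\mathcal V$ by a constant on $\mathcal C$. By Morrey's lemma on $\varepsilon$-conformal maps, $\mathcal A(u)$ is the infimum of $\mathcal D$ over the reparametrizations of $u$ that belong to $\mathcal C$.

An *$h$-surface* is a smooth solution of the differential equations in (1.1), with $h$ in place of $H$, on any domain. An *$h$-bubble* is a nonconstant $h$-surface defined on $\mathbb S^2=\mathbb C\cup\{\infty\}$.

Let $I$ be the isoperimetric profile of the simply connected three-dimensional space of constant curvature $-H_X^2$. It is increasing and subadditive, and $I(v)\ge(36\pi v^2)^{1/3}$.

**Lemma 2.1.** *A compactly supported integral $2$-cycle $T$ in $X$ has mass at least $I(|T(\Theta)|)$. In particular, $I(|\mathcal V(u)-\mathcal V(v)|)\le\mathcal A(u)+\mathcal A(v)$ for $u,v\in\mathcal C$.*

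**Proof.** Let $E$ be a bounded smooth domain on whose boundary $z$ is a Morse function, and let $m(z)$ be the Lebesgue measure of its section at height $z$. The section has area $Jm$ in a flat plane, so its boundary has length at least $(4\pi Jm)^{1/2}$. If $\beta$ is the normal speed of this boundary as $z$ varies, then $\int\beta\,ds=Jm'$. By the coarea formula,
$$
|\partial E|=\int dz\int\sqrt{1+\beta^2}\,ds\ \ge\ \int\big(4\pi Jm+J^2m'^2\big)^{1/2}dz .
$$
The last integral is the boundary area of the solid of revolution with the same $m$ in the group with matrix $H_X\mathrm{Id}$. That group has constant curvature $-H_X^2$ and the same volume form as $X$. Hence $|\partial E|\ge I(|E|)$, and by approximation this extends to bounded sets of finite perimeter.

Finally, $T$ is the boundary of a compactly supported integer valued $BV$ function $\vartheta$. The perimeters of the sets $\{\pm\vartheta\ge k\}$, $k\ge1$, add up to the mass of $T$, and we conclude by subadditivity. ∎

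### 2.2. The potential well

Fix $H>H_X$. Given a bounded continuous function $\chi\ge0$ on $X$, put $\mathcal N(u)=\int\chi(u)|u_1\wedge u_2|$. We consider the following condition.

**(w)** There exist $\chi$, $n_0>0$ and $\ell\in\mathbb R$ such that the set $\mathcal U=\{u\in\mathcal C:\mathcal N(u)\le n_0,\ \mathcal E_H(u)\le\ell\}$ satisfies
$$
\inf_{\mathcal U}\mathcal E_H<\ell,\qquad \sup_{\mathcal U}\mathcal N<n_0,\qquad \sup_{\mathcal U}|\mathcal V|<\infty .
$$

**Theorem 2.2.** *Let $H>H_X$ and assume* (w). *Then there is an $H$-disc with $\mathcal E_H<\ell$ and $\mathcal N<n_0$, and there is an $H$-disc which violates at least one of these inequalities.*

On conformal maps $\mathcal E_H=\mathcal A+2H\mathcal V$, so the two discs are distinct. Theorems 1.1 and 1.2 therefore follow from Theorem 2.2 and the next lemma.

**Lemma 2.3.** *Condition* (w) *holds under the hypotheses of Theorem 1.1, and under those of Theorem 1.2.*

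**Proof.** In the first case take $\chi=1$ and $v\in\mathcal C$ with $d:=\mathcal D(v)<a(H)$. Let $G(s)=s-2HI^{-1}(s)$, and let $s_0$ be the area of the sphere of mean curvature $H$ in the space of curvature $-H_X^2$. The formulas for the area and volume of a ball give $G(s_0)=2a(H)$, so that $s_0>G(s_0)>2d$. By Lemma 2.1,
$$
\mathcal E_H(u)-\mathcal E_H(v)\ge G(\mathcal A(u)+d)-2d\qquad\text{for } u\in\mathcal C .
$$
Choose $n_0=s_0-d$, and $\ell$ with $0<\ell-\mathcal E_H(v)<G(s_0)-2d$. Then $v\in\mathcal U$, and $\sup_{\mathcal U}\mathcal A<n_0$ because $G$ is continuous. Lemma 2.1 bounds $\mathcal V$ on $\mathcal U$.

In the second case let $\rho$ be the distance from the centre of the ball $B_R$. Choose $R'>R$ with $H<\coth R'$, and put $\chi=\min\{(\rho-R)^+,R'-R\}$. We may use the primitive $b(\rho)\,d\sigma$, where $b(\rho)=\int_0^\rho\sinh^2$ and $d\sigma$ is the solid angle form. The function $k=\sinh^2-2Hb$ has positive derivative on $(0,R']$, and $k\ge c\sinh^2$ there for some $c>0$. Since
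$$
|u^*d\sigma|\sinh^2\rho(u)\le|u_1\wedge u_2|,\tag{2.2}
$$
we have $\mathcal A+2H\mathcal V\ge c\mathcal A$ on the maps of $\mathcal C$ with values in $B_R$. Let $e$ be the infimum of $\mathcal A+2H\mathcal V$ over these maps. By Morrey's lemma it is also the infimum of $\mathcal E_H$ over them.

Given $u\in\mathcal C$, let $v$ and $v'$ be its nearest point projections on $B_R$ and $B_{R'}$. For $R\le\rho\le R'$ and a suitable $c'>0$,
$$
\sinh^2R+2H\big(b(\rho)-b(R)\big)=\sinh^2\rho-\big(k(\rho)-k(R)\big)\le\big(1-2c'(\rho-R)\big)\sinh^2\rho .
$$
Apply this at $\min\{\rho(u),R'\}$ wherever $\rho(u)>R$. By (2.2),
$$
\mathcal A(u)+2H\mathcal V(v')\ge\mathcal A(v)+2H\mathcal V(v)+2c'\mathcal N(u),\qquad |\mathcal V(v')-\mathcal V(v)|\le C\mathcal N(u).
$$
The cycle defined by $u$ minus $v'$ has mass at most $2\mathcal N(u)/(R'-R)$. Hence $|\mathcal V(u)-\mathcal V(v')|\le C\mathcal N(u)^{3/2}$ by Lemma 2.1. If $n_0$ is small and $\mathcal N(u)\le n_0$, it follows that
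$$
\mathcal E_H(u)\ge\mathcal A(v)+2H\mathcal V(v)+c'\mathcal N(u)\ge e+c'\mathcal N(u).
$$
Take $\ell=e+c'n_0/2$. Then $\inf_{\mathcal U}\mathcal E_H=e$ and $\mathcal N\le n_0/2$ on $\mathcal U$. Moreover $\mathcal A(v)$ is bounded for $u\in\mathcal U$, and hence so are $\mathcal V(v)$ and $\mathcal V(u)$. ∎

### 2.3. Estimate of the mountain pass level

From now on we assume (w). For $t\ge1$ set
$$
\mathcal F_t=t\mathcal D+2H\mathcal V=t\,\mathcal E_{H/t},\qquad e(t)=\inf\{\mathcal F_t(u):u\in\mathcal C,\ \mathcal N(u)\le n_0\}.
$$
Fix $\ell_0\in(e(1),\ell)$, and then $t_1>1$ such that $H/t_1>H_X$ and $e(t_1)<\ell_0$. We always take $t\in[1,t_1]$.

A path $\pi\colon[0,1]\to\mathcal C$ is *admissible* for $\mathcal F_t$ if it is continuous in $\mathcal C_\alpha$ for some $\alpha>1$, if $\mathcal F_t<\ell_0$ at both endpoints, and if $\mathcal N(\pi(0))<n_0<\mathcal N(\pi(1))$. Let $c(t)$ be the infimum of $\max_\pi\mathcal F_t$ over the admissible paths.

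**Lemma 2.4.** $\ell\le c(t)<\infty$.

**Proof.** An admissible path meets $\{\mathcal N=n_0\}$, where $\mathcal F_t\ge\mathcal E_H>\ell$.

The cylinder $\{|x|\le R,\ 0\le z\le T\}$ has volume $\pi R^2\Phi(T)$ and boundary area $\pi R^2(1+J(T))+O(R)$. Since $H/t>H_X$, we can fix $T$ with $t(1+J(T))<2H\Phi(T)$. Attach the boundary of the cylinder, with the inner orientation, to a spanning disc by means of an arc, and apply Morrey's lemma. Letting $R\to\infty$ shows that $\mathcal F_t$ is unbounded below on $\mathcal C$. A map with $\mathcal F_t<e(t)$ has $\mathcal N>n_0$, and $\mathcal C_\alpha$ is homeomorphic to a convex set (Section 3.1). Thus admissible paths exist. ∎

The next estimate is the one that restores compactness. The bubble in it need not have least energy, nor curvature exactly $H/t$.

**Proposition 2.5.** *Suppose that $e(t)$ is attained at an $(H/t)$-disc $\underline u$. If $\omega$ is an $h$-bubble with $0<h\le H/t$, then*
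$$
c(t)<e(t)+t\mathcal Z(\omega).
$$

Its proof rests on the following lemma.

**Lemma 2.6.** *Let $\omega=(x,z)$ be an $h$-bubble with $0<h\le H'$. Then $\mathcal Z(\omega)>0$. Moreover there is a path $\omega^\tau=(\sigma(\tau)x,s(\tau)z)$, $\tau\in[0,1]$, such that $\omega^0=0$, $\mathcal E_{H'}(\omega^1)<0$, and $\mathcal E_{H'}(\omega^\tau)\le\mathcal Z(\omega)$ with equality only if $\omega^\tau=\omega$.*

**Proof.** Write $Z=\mathcal Z(\omega)$. Since $\omega$ is critical for $\mathcal E_h$, differentiating along $(\sigma x,z)$ shows that the integral in (2.1) vanishes. If $z$ were constant, $x$ would therefore be constant too. Hence $Z>0$. Also, $x$ is nonconstant by conformality. By (2.1),
$$
\mathcal E_{H'}(\sigma x,sz)=s^2Z+\sigma^2q(s),\qquad q(1)=\frac12\Big(1-\frac{H'}h\Big)\int|e^{-zA}\nabla x|^2,
$$
where $q$ is smooth.

If $h<H'$, then $q(s_1)<0$ for some $s_1\in(0,1)$. Move $(\sigma,s)$ along segments from $(0,0)$ to $(0,s_1)$, and then to $(\sigma_1,s_1)$ with $\sigma_1$ large.

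If $h=H'$, then $q(1)=0$, and criticality with respect to $s$ gives $q'(1)=-2Z$. Along the curve $\sigma^2=1+k(s-1)$ the energy has a critical point at $s=1$, with second derivative $2Z+q''(1)-4kZ$. Fix $k$ so that this is negative. For small $\eta>0$, the point $(1,1)$ is then the strict maximum on the arc $|s-1|\le\eta$, and $q(1-\eta)>0>q(1+\eta)$. At the end $s=1-\eta$ we continue the arc by decreasing first $\sigma$ and then $s$ to $0$. At the other end we increase $\sigma$ until the energy is negative. The energy decreases along both continuations. ∎

**Proof of Proposition 2.5.** Put $H'=H/t$. Choose an interior point where $\underline u$ is an immersion, and a complex coordinate $w$ centred there. Left translations change $\mathcal V$ by a constant on $\mathcal C$, so we may assume $\underline u(0)=0$.

After a Möbius transformation and a left translation, $\omega(\infty)=0$ and the height function of $\omega$ has nonzero differential at $\infty$. The normal of $\omega$ at $\infty$ is then not vertical. The map $(x,z)\mapsto(-x,z)$ is an orientation preserving isometry. Applying it to $\omega$ if necessary, we may assume that this normal differs from the normal of $\underline u$ at $0$. Write
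$$
\underline u(w)=\operatorname{Re}(bw)+O(|w|^2),\qquad \omega(w)=\operatorname{Re}(b'/w)+O(|w|^{-2}).
$$
The vectors $b,b'\in\mathbb C^3\setminus\{0\}$ satisfy $b\cdot b=b'\cdot b'=0$ for the bilinear product. They are not proportional, because the normals differ. Isotropic subspaces of $\mathbb C^3$ have dimension at most one, so $b\cdot b'\ne0$. After rotating the domain of $\omega$ we have $b\cdot b'>0$. None of these operations changes $\mathcal Z(\omega)$.

Let $\omega^\tau=\operatorname{Re}(b_\tau/w)+O(|w|^{-2})$ be the path of Lemma 2.6. Fix $T>0$ with $2e^{2T}b\cdot b'>|b|^2+|b'|^2$. For small $\varepsilon>0$ define
$$
u^\tau=\underline u\quad\text{for }|w|\ge\varepsilon e^T,\qquad u^\tau(w)=\omega^\tau(w/\varepsilon^2)\quad\text{for }|w|\le\varepsilon e^{-T},
$$
and let the coordinates of $u^\tau$ be harmonic in the remaining annulus.

On the annulus and on the two discarded discs all maps are $O(\varepsilon)$. There the metric is Euclidean up to $O(\varepsilon)$, and $\Theta=O(\varepsilon)$. Up to $O(\varepsilon^2)$, the boundary values on the annulus are
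$$
f_+=\varepsilon e^T\operatorname{Re}(be^{i\theta}),\qquad f_-=\varepsilon e^T\operatorname{Re}(b_\tau e^{-i\theta}).
$$
With norms taken in $L^2(d\theta)$, the Dirichlet energy of their harmonic extension is
$$
\tfrac12\coth(2T)\big(\|f_+\|^2+\|f_-\|^2\big)-\frac{(f_+,f_-)}{\sinh 2T},
$$
while the discarded discs carry $\frac12(\|f_+\|^2+\|f_-\|^2)+O(\varepsilon^3)$. Therefore, uniformly in $\tau$,
$$
\mathcal E_{H'}(u^\tau)=\mathcal E_{H'}(\underline u)+\mathcal E_{H'}(\omega^\tau)+\frac{\pi\varepsilon^2}{2\sinh2T}\Big(|b|^2+|b_\tau|^2-2e^{2T}\operatorname{Re}(b\cdot b_\tau)\Big)+O(\varepsilon^3).
$$
The bracket is negative near the parameters where $\omega^\tau=\omega$. Away from them, $\mathcal E_{H'}(\omega^\tau)$ is bounded by a number less than $\mathcal Z(\omega)$. Hence $\max_\tau\mathcal F_t(u^\tau)<e(t)+t\mathcal Z(\omega)$ for small $\varepsilon$.

As $\varepsilon\to0$ we have $\mathcal F_t(u^0)\to e(t)<\ell_0$ and $\mathcal N(u^0)\to\mathcal N(\underline u)<n_0$. Also $\mathcal F_t(u^1)<e(t)$ for small $\varepsilon$, which forces $\mathcal N(u^1)>n_0$. So the path is admissible. ∎

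## 3. Perturbed problems

For $\alpha\ge1$ close to $1$ put
$$
f_\alpha=\frac{(1+|\nabla u|^2)^\alpha-1}{2\alpha},\qquad \mu=(1+|\nabla u|^2)^{\alpha-1},\qquad \mathcal D^\alpha(u)=\int_Df_\alpha,\qquad \mathcal F^\alpha_t=t\mathcal D^\alpha+2H\mathcal V .
$$
Then $\mathcal F_t^\alpha\ge\mathcal F_t$, and
$$
0\le\mu|\nabla u|^2-2f_\alpha\le2(\alpha-1)f_\alpha.\tag{3.1}
$$
For $\alpha>1$ define $c^\alpha(t)$ like $c(t)$, using $\mathcal F^\alpha_t$ and paths in $\mathcal C_\alpha$. Set $c^1=c$. The level $c^\alpha(t)$ is at least $\ell$ and is nondecreasing in $t$. On a fixed admissible path, $\mathcal F^\alpha_{t'}\to\mathcal F_t$ uniformly as $(\alpha,t')\to(1,t)$. Hence
$$
\limsup_{(\alpha,t')\to(1,t)}c^\alpha(t')\le c(t).\tag{3.2}
$$

For $\alpha>1$ we call $u\in\mathcal C_\alpha$ *$(\alpha,t)$-critical* if the following two conditions hold.

**(c₁)** $d\mathcal F^\alpha_t(u)Y\ge0$ for every $Y\in W^{1,2\alpha}$ whose trace is $\gamma'(\varphi_u)(\varphi_v-\varphi_u)$ for some $v\in\mathcal C_\alpha$.

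**(c₂)** $\int_D\big(\mu\langle u_i,u_j\rangle-f_\alpha\delta_{ij}\big)\partial_i\xi^j=0$ for every smooth vector field $\xi$ on $\overline D$ which is tangent to $\partial D$ and vanishes at the cube roots of unity.

The integral in (c₂) is the derivative at $s=0$ of $\mathcal D^\alpha(u\circ\phi^\xi_s)$, where $\phi^\xi_s$ is the flow of $\xi$. By a *$(1,t)$-critical* map we mean an $(H/t)$-disc in $\mathcal C$. By conformality it satisfies both conditions.

Taking $v=u$ in (c₁) shows that a critical map solves the Euler–Lagrange system in $D$. It is of class $C^1$ there (Lemma A.1). The Lagrangian does not depend on $x$ itself, so the equations for $x$ are conservation laws. Multiply them by $x-x_0$, with $x_0\in\mathbb R^2$, and integrate over a disc $B$ with $u\in C^1(\overline B)$. With $\partial_n$ and $\partial_s$ the normal and tangential derivatives, we get
$$
\begin{aligned}
\int_B\big(t\mu|e^{-zA}\nabla x|^2&+4H\Phi(z)\det\nabla x\big)\\
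&=\int_{\partial B}\big(t\mu\,e^{-zA}(x-x_0)\cdot e^{-zA}\partial_nx+2H\Phi(z)\det(x-x_0,\partial_sx)\big).
\end{aligned}\tag{3.3}
$$

We need two results about critical maps. The first is proved in Section 3.2 and the second in the Appendix.

**Proposition 3.1.** *For every $\delta\in(0,t_1-1)$ there is $C_\delta$ with the following property. For every $\alpha>1$ close to $1$ there are $t\in(1,1+\delta)$ and an $(\alpha,t)$-critical map $u$ such that $\mathcal F_t^\alpha(u)=c^\alpha(t)$ and $\mathcal D^\alpha(u)\le C_\delta$.*

**Proposition 3.2.** *Let $u^n$ be $(\alpha_n,t_n)$-critical, where $\alpha_n\ge1$, $\alpha_n\to1$, $t_n\to t$ and $\sup_n\mathcal D^{\alpha_n}(u^n)<\infty$. Then, along a subsequence, there is an $(H/t)$-disc $u\in\mathcal C$ with $\mathcal N(u)\le\liminf\mathcal N(u^n)$ for which one of the following holds:*

*(i) $\mathcal F_{t_n}^{\alpha_n}(u^n)\to\mathcal F_t(u)$ and $\mathcal N(u^n)\to\mathcal N(u)$;*

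*(ii) there is a $(\lambda H/t)$-bubble $\omega$, with $0<\lambda\le1$, such that $\liminf\mathcal F^{\alpha_n}_{t_n}(u^n)\ge\mathcal F_t(u)+t\mathcal Z(\omega)$.*

### 3.1. Convex structure of the class $\mathcal C_\alpha$

As in [21], we identify $\mathcal C_\alpha$, for $\alpha>1$, with a convex set. Let
$$
\mathcal Y=W^{1-1/(2\alpha),2\alpha}(\partial D)\times W^{1,2\alpha}_0(D,\mathbb R^3).
$$
Let $\mathcal M\subset\mathcal Y$ be the closed convex set of pairs $(\psi,v)$ such that $\theta+\psi$ is nondecreasing and $\psi$ vanishes at the cube roots of unity. Take a bounded linear extension $\psi\mapsto\tilde\psi\in W^{1,2\alpha}(D)$ and a cut-off $\eta$ equal to $0$ near the origin and to $1$ near $\partial D$. Then
$$
(\psi,v)\mapsto\eta\,\gamma(\theta+\tilde\psi)+v
$$
is a $C^1$ map from $\mathcal Y$ to $W^{1,2\alpha}$, and it restricts to a homeomorphism of $\mathcal M$ onto $\mathcal C_\alpha$.

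A bound on $\mathcal D^\alpha(u)$ bounds $\operatorname{dist}(u,\Gamma)$ in $W_0^{1,2\alpha}$, and hence in $L^\infty$. So the bounded subsets of $\mathcal M$ are exactly those on which $\mathcal D^\alpha$ is bounded. Condition (c₁) says that the *slope*
$$
\sup\{d\mathcal F^\alpha_t(y)(y-y'):y'\in\mathcal M,\ \|y-y'\|\le1\}
$$
vanishes. If $Y$ is tangent to $\Gamma$ along $\partial D$, then $d\mathcal V(u)Y=\int\langle Y,u_1\wedge u_2\rangle$, with no boundary term. This is clear for smooth elements of $\mathcal Y$ and follows in general by density.

Choose an auxiliary metric on $\mathbb R^3$, Euclidean at infinity, for which $\gamma$ is a geodesic. For nearby points put $P(p,q)=\exp_p^{-1}q$ in this metric. If $u,v\in\mathcal C_\alpha$ are uniformly close, then $P(u,v)$ has the trace required in (c₁).

**Lemma 3.3.** *Let $\alpha\ge1$, and let $u,v\in\mathcal C_\alpha$ have $L^\infty$ norm and $\mathcal D^\alpha$ at most $M$. If $\kappa=\|u-v\|_\infty$ is small, then*
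$$
|\mathcal V(u)-\mathcal V(v)|\le C\kappa,\qquad t\mathcal D^\alpha(v)\ge t\mathcal D^\alpha(u)+d\mathcal F_t^\alpha(u)P(u,v)-C\kappa,
$$
*where $C$ depends on $M$ but not on $\alpha$ or $t$.*

**Proof.** For the first inequality, integrate $d\mathcal V$ along the homotopy $\exp_u(sP(u,v))$.

For the second, note that $Y=P(u,v)$ satisfies
$$
|Y|\le C\kappa,\qquad |\nabla(Y-v+u)|\le C\kappa(|\nabla u|+|\nabla v|).
$$
Hence $d\mathcal F^\alpha_t(u)Y=t\int\mu\langle\nabla u,\nabla v-\nabla u\rangle+O(\kappa)$, with the metric evaluated at $u$. Now use the convexity of $f_\alpha$ in the gradient. Evaluating the metric at $u$ instead of $v$ changes $\mathcal D^\alpha(v)$ by $O(\kappa)$. ∎

For fixed $\alpha>1$, it follows that a bounded sequence $(u^k)$ whose slope tends to $0$ has a convergent subsequence. Indeed, a subsequence converges weakly and uniformly to some $u\in\mathcal C_\alpha$, and $d\mathcal F_t^\alpha(u^k)P(u^k,u)\ge-o(1)$. Lemma 3.3 gives $\limsup\mathcal D^\alpha(u^k)\le\mathcal D^\alpha(u)$, and strict convexity gives strong convergence.

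### 3.2. Proof of Proposition 3.1

By (3.2), $\ell\le c^\alpha\le c(t_1)+1$ on $[1,t_1]$ when $\alpha$ is close to $1$. Being monotone, $c^\alpha$ has derivative at most $L=(c(t_1)+1-\ell)/\delta$ at some $t\in(1,1+\delta)$. Write $\mathcal F=\mathcal F^\alpha_t$ and $c=c^\alpha(t)$.

Let $\varepsilon_k\downarrow0$. For large $k$ there is a path $\pi_k$, admissible for $\mathcal F^\alpha_{t+\varepsilon_k}$ and hence for $\mathcal F$, on which $\mathcal F+\varepsilon_k\mathcal D^\alpha\le c+(L+2)\varepsilon_k$. Thus every point of $\pi_k$ satisfies
$$
\mathcal F<c-\varepsilon_k,\qquad\text{or else}\qquad \mathcal F\le c+(L+2)\varepsilon_k\ \text{ and }\ \mathcal D^\alpha\le L+3.\tag{3.4}
$$
Let $\mathcal K$ be the set of maps that satisfy (c₁), $\mathcal F=c$ and $\mathcal D^\alpha\le L+4$. It is compact, possibly empty. Suppose that no point of $\mathcal K$ satisfies (c₂). We construct two deformations.

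Cover $\mathcal K$ by finitely many bounded open sets $O_j\subset\{\mathcal F>\ell_0\}$, on each of which the integral in (c₂) is less than $-1$ for some field $\xi_j$. Choose continuous functions $\rho_j\ge0$ vanishing outside $O_j$, whose sum $\rho$ is at most $1$ and equals $1$ near $\mathcal K$. Put $\xi(u)=\sum\rho_j(u)\xi_j$. Since $\mathcal V$ is invariant under reparametrization, a change of variables gives
$$
\mathcal F(u\circ\phi_s^{\xi(u)})\le\mathcal F(u)-s\rho(u)+Cs^2\rho(u)^2 .
$$
For a small fixed $s>0$, the map $\Psi_1(u)=u\circ\phi_s^{\xi(u)}$ is continuous on $\mathcal C_\alpha$, does not increase $\mathcal F$, and fixes the points of $\{\mathcal F\le\ell_0\}$. Moreover $\mathcal F\circ\Psi_1<c$ on a neighbourhood $O$ of $\mathcal K$.

Next, fix a neighbourhood $O'$ of $\mathcal K$ at positive distance from the complement of $O$. By Section 3.1, for small $\varepsilon_*>0$ the slope has a positive lower bound on
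$$
\{|\mathcal F-c|\le\varepsilon_*,\ \mathcal D^\alpha\le L+4\}\setminus O' .
$$
Also, $\mathcal D^\alpha$ is Lipschitz on bounded sets. Run the pseudo-gradient flow on the convex set $\mathcal M$ [23, Section II.12], cut off outside this region, for a short time. We obtain $\varepsilon>0$ and a continuous map $\Psi_0$ which does not increase $\mathcal F$, fixes the points of $\{\mathcal F\le\ell_0\}$, and sends
$$
\{\mathcal F\le c+\varepsilon,\ \mathcal D^\alpha\le L+3\}\quad\text{into}\quad\{\mathcal F\le c-\varepsilon\}\cup O .
$$
By (3.4), for large $k$ we have $\mathcal F<c$ on the admissible path $\Psi_1\circ\Psi_0\circ\pi_k$. This contradicts the definition of $c$. ∎

## 4. Proof of the main theorems

It remains to prove Theorem 2.2. We first find a second solution for a sequence of curvatures tending to $H$. Then we pass to the limit by means of an area bound.

### 4.1. Curvatures close to $H$

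**Lemma 4.1.** *For every $t\in[1,t_1]$, the infimum $e(t)$ is attained at an $(H/t)$-disc with $\mathcal N<n_0$.*

**Proof.** As $\alpha\to1$, the infimum of $\mathcal F^\alpha_t$ on $\mathcal C_\alpha\cap\{\mathcal N\le n_0\}$ tends to $e(t)<\ell_0$. Minimizing sequences therefore lie in $\mathcal U$, and by (w) their $\mathcal D^\alpha$ is bounded independently of $\alpha$.

Under weak convergence in $W^{1,2\alpha}$, the functionals $\mathcal D^\alpha$ and $\mathcal N$ are lower semicontinuous and $\mathcal V$ is continuous. So there is a minimizer. It lies in $\mathcal U$, where the constraint is inactive, and hence it is $(\alpha,t)$-critical. In either case of Proposition 3.2, the limit disc satisfies $\mathcal N\le\sup_{\mathcal U}\mathcal N<n_0$ and $\mathcal F_t\le e(t)$. ∎

We call an $(\alpha,t)$-critical map $u$ *large* if $\mathcal F_t^\alpha(u)\le c^\alpha(t)$ and at least one of the inequalities $\mathcal F^\alpha_t(u)\ge\ell$, $\mathcal N(u)\ge n_0$ holds.

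**Lemma 4.2.** *If the maps $u^n$ in Proposition 3.2 are large, so is $u$.*

**Proof.** In case (i) this follows from (3.2). In case (ii), by (3.2), Lemma 4.1 and Proposition 2.5,
$$
\mathcal F_t(u)\le c(t)-t\mathcal Z(\omega)<e(t).
$$
Hence $\mathcal N(u)>n_0$. ∎

The maps given by Proposition 3.1 are large. Let $\alpha\to1$ with $\delta$ fixed. We conclude that *for every small $\delta>0$ there is a large $(H/t)$-disc with $1\le t\le1+\delta$.*

### 4.2. The curvature $H$

The bound $C_\delta$ blows up as $\delta\to0$. The following estimate replaces it.

**Lemma 4.3.** *There is a constant $C$ such that $\mathcal D(u)\le C(1+\mathcal F_t(u)^+)$ for every $t\in[1,t_1]$ and every $(H/t)$-disc $u$.*

**Proof.** Put $h=H/t$. Apply (3.3) with $\alpha=1$, $B=D$ and $x_0=0$. By conformality, the boundary term is bounded by a constant depending on $\Gamma$. Thus (2.1) gives
$$
\mathcal Z(u)\le\mathcal E_h(u)+C.\tag{4.1}
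$$

We now work in the induced metric. Let $N$ be the unit normal, $S$ the second fundamental form and $\nu=\langle N,\partial_z\rangle$. Then $|\nabla z|^2=1-\nu^2$, so that $\int(1-\nu^2)\,dA=2\mathcal Z(u)$.

Branch points enter the Gauss–Bonnet formula with a favourable sign [13]: the total Gauss curvature of $u$ is at least $2\pi$ minus the total curvature of $\Gamma$. The Gauss equation then gives $\int|S|^2dA\le C(1+\mathcal A(u))$. Since $\partial_z$ is left invariant, $|\nabla\nu|\le|S|+C$. Hence
$$
\int|\nabla\nu|^2\,dA\le C(1+\mathcal A(u)).\tag{4.2}
$$

The Hessian of $z$ in $X$ is left invariant, has trace $-2H_X$, and has $\partial_z$ in its kernel. On the surface, therefore,
$$
\Delta z=2h\nu-2H_X-\operatorname{Hess}z(N,N),\qquad |\operatorname{Hess}z(N,N)|\le C(1-\nu^2).
$$
It follows that $\nu\Delta z\ge2(h-H_X)-C(1-\nu^2)$. The function $\nu$ is bounded and belongs to $H^1$, and $z$ is smooth on $\overline D$, so we may integrate by parts. By (4.2),
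$$
2(h-H_X)\mathcal A(u)\le C\mathcal Z(u)+\operatorname{length}(\Gamma)+C\,\mathcal Z(u)^{1/2}(1+\mathcal A(u))^{1/2}.
$$
Since $h\ge H/t_1>H_X$, we obtain $\mathcal D(u)=\mathcal A(u)\le C(1+\mathcal Z(u))$. Now use (4.1). ∎

**Proof of Theorem 2.2.** Lemma 4.1 with $t=1$ gives the first disc. By Section 4.1 there are large $(H/t_n)$-discs $u^n$ with $t_n\to1$. They satisfy $\mathcal F_{t_n}(u^n)\le c(t_1)$, so $\mathcal D(u^n)$ is bounded by Lemma 4.3. Proposition 3.2 with $\alpha_n=1$ and Lemma 4.2 yield a large $H$-disc, which is the second one. ∎

We close by showing that the theorems fail at the critical curvature.

**Example 4.4.** Let $\Gamma$ be the circle $\{|x|=R,\ z=0\}$, oriented counterclockwise, and let $u$ be any $H_X$-disc. We have
$$
2H_X\Phi=1-J,\qquad \int\det\nabla x=\pi R^2,\qquad \int J\det\nabla x=\int\nu\,dA,\qquad \int|e^{-zA}\nabla x|^2=\int(1+\nu^2)\,dA .
$$
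So (3.3), with $\alpha=t=1$ and $H=H_X$, reads
$$
\int(1-\nu)^2\,dA+2\pi R^2=\int_{\partial D}x\cdot\partial_nx\le2\pi R^2 .
$$
Hence $\nu\equiv1$. The flat disc in $\{z=0\}$ is thus the only $H_X$-disc spanning $\Gamma$.

## Appendix. Convergence of critical maps

### A.1. Local estimates

The local theory is that of [18], with left translations taking the place of compactness of the target. If $u$ is $(\alpha,t)$-critical and $0<r\le1$, then every left translate $v$ of $u(p+r\,\cdot)$ solves
$$
\Delta v+(\alpha-1)\frac{\nabla|\nabla v|^2\cdot\nabla v}{r^2+|\nabla v|^2}=\frac{2H}{t}\,\frac{r^{2(\alpha-1)}}{(r^2+|\nabla v|^2)^{\alpha-1}}\,v_1\wedge v_2 .\tag{A.1}
$$

**Lemma A.1.** *If $\alpha-1$ is small, then $u\in W^{2,4}_{\rm loc}(D)$, and the following hold uniformly in $\alpha,t,p,r$.*

*(a) Local bounds on $v$ and $|\nabla v|$ give local bounds on $v$ in $W^{2,4}$.*

*(b) For every $\eta>0$ there is $\varepsilon>0$ such that $D_r(p)\subset D$ and $\int_{D_r(p)}|\nabla u|^2\le\varepsilon$ imply $r|\nabla u(p)|\le\eta$.*

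*The same statements hold for $h$-surfaces with $0\le h\le H$.*

**Proof.** The map $u$ is continuous, so its regularity is a question in a single chart. It follows from Morrey's theorem [16, Theorem 1.11.1′], as in [18, Proposition 2.3] and [2, Appendix].

If $v(0)=0$ and $|\nabla v|\le2$ on $D$, then $v$ takes values in a fixed compact set. By (A.1), the coordinate Laplacian of $v$ is bounded by $C(\alpha-1)|\nabla^2v|+C$. For small $\alpha-1$, the Calderón–Zygmund inequality bounds $v$ in $W^{2,4}(D_{1/2})\subset C^{1,1/2}$. Covering by small discs gives (a).

For (b), let $q$ maximize $(r/2-|q-p|)|\nabla u(q)|$ on $\overline{D_{r/2}(p)}$. If the maximum is at least $2$, rescale at $q$ by $|\nabla u(q)|^{-1}$. We get a map $v$ as above with $|\nabla v(0)|=1$, and the $C^{1,1/2}$ bound forces a definite amount of energy. For small $\varepsilon$ this is impossible, so $r|\nabla u|\le8$ on $D_{r/4}(p)$. Then (b) follows from (a) by interpolation. ∎

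In the rest of the Appendix, $(u^n)$ is as in Proposition 3.2. By (3.1), $\int\mu_n|\nabla u^n|^2$ is bounded.

**Lemma A.2.** *Let $v^n$ be left translates of $u^n(p_n+r_n\,\cdot)$, with $r_n\le1$. Suppose that on each compact subset of a domain $\Omega$ they are eventually defined and bounded, together with their gradients. Then a subsequence converges in $C^1_{\rm loc}(\Omega)$ to a $(\lambda H/t)$-surface $v$ of finite energy, where $\lambda=\lim r_n^{2(\alpha_n-1)}$. If $v$ is nonconstant, then $\lambda>0$.*

**Proof.** Convergence and the equation follow from Lemma A.1(a) and (A.1). The last assertion follows from
$$
\int|\nabla v^n|^{2\alpha_n}\le r_n^{2(\alpha_n-1)}\int\mu_n|\nabla u^n|^2 .
$$

It remains to show that $Q(v)=|v_1|^2-|v_2|^2-2i\langle v_1,v_2\rangle$ vanishes. Take $\eta\in C_c^\infty(\Omega,\mathbb C)$ and put $\eta_n=\eta((\cdot-p_n)/r_n)$. Its Cauchy transform $\zeta_n=\frac1{\pi w}*\eta_n$ is bounded in $C^1(\mathbb C)$, uniformly in $n$. The field
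$$
\zeta_n(w)-w^2\,\overline{\zeta_n(1/\bar w)}
$$
is tangent to $\partial D$ and bounded in $C^1(\overline D)$, and its second term is holomorphic in $D$. Subtract the conformal vector field of $D$ that has the same values at the cube roots of unity. We obtain a field $\xi_n$ which is allowed in (c₂), with $\bar\partial\xi_n=\eta_n$ and $|\nabla\xi_n|\le C$. By (c₂) and (3.1),
$$
\Big|\operatorname{Re}\int\mu_nQ(u^n)\eta_n\Big|=\frac12\Big|\int\big(\mu_n|\nabla u^n|^2-2f_{\alpha_n}\big)\operatorname{div}\xi_n\Big|\le C(\alpha_n-1).
$$
Multiply by $r_n^{2(\alpha_n-1)}\le1$, rescale, and let $n\to\infty$. This gives $\operatorname{Re}\int Q(v)\eta=0$. ∎

In the next lemma, "$v$ has trace $g$" means that $\operatorname{dist}(v,q)$ has Sobolev trace $\operatorname{dist}(g,q)$ for every $q\in X$.

**Lemma A.3.** *Let $v$ be an $h$-surface of finite energy, with $0\le h\le H$.*

*(a) Isolated singularities of $v$ are removable.*

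*(b) If the domain is a disc or a half-plane and $v$ has a continuous trace with values in $\Gamma$, then $v$ is smooth up to the boundary. If the trace is constant, so is $v$.*

**Proof.** (a) By the monotonicity formula and homogeneity, a compact piece of $v$ with small area lies close to its boundary. Apply this to the annuli between circles around the singular point whose images are short. These annuli are connected, so their images have small diameter. Thus $v$ extends continuously. It is then a continuous weak solution, and hence smooth.

(b) We argue as in [17]. Let $p$ tend to a boundary point $p_0$, let $d$ be its distance from the boundary, and put $f=\operatorname{dist}(v,g(p_0))$. By Lemma A.1(b), the oscillation of $f$ on $D_{d/2}(p)$ tends to $0$. By Poincaré's inequality, its mean there is at most the supremum of its trace in $D_{3d}(p)$ plus $C\|\nabla v\|_{L^2(D_{3d}(p))}$, which also tends to $0$. So $v$ is continuous up to the boundary.

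We now use the classical boundary theory ([9]; see also [5, Chapters 2 and 3]). A weakly conformal solution which is continuous up to the boundary and maps it into a smooth curve is smooth up to the boundary. Unless it is constant, its gradient has only isolated zeros there. If the trace is constant, conformality gives $\nabla v=0$ on the whole boundary, so $v$ is constant. ∎

### A.2. Proof of Proposition 3.2

We pass to subsequences without comment. Put $d(p)=1-|p|$ and $B_\rho(p)=D_{\rho d(p)}(p)$.

*Step 1: concentration points.* If $d(p_n)|\nabla u^n(p_n)|\to\infty$, then by Lemma A.1(b) there is a fixed $\varepsilon_0>0$ with $\liminf\int_{B_\rho(p_n)}|\nabla u^n|^2\ge\varepsilon_0$ for every $\rho\in(0,1)$. So there is a maximal finite family of such sequences $p_n^1,\dots,p_n^k$, with $k\ge0$, whose mutual hyperbolic distances in $D$ are bounded away from zero. By maximality, for each $\rho$ the functions $d\,|\nabla u^n|$ are uniformly bounded on
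$$
\Omega_n(\rho)=D\setminus\bigcup_iB_\rho(p_n^i).
$$
We may assume that each $p_n^i$ converges in $\overline D$. Let $S$ be the set of the limits.

*Step 2: the limit disc.* By the Courant–Lebesgue lemma and the three point condition, the functions $\varphi_{u^n}$ converge uniformly. For $q\in X$, the functions $\operatorname{dist}(u^n,q)$ are bounded in $H^1(D)$. With Step 1, this shows that $u^n$ and $|\nabla u^n|$ are locally bounded in $D\setminus S$. By Lemma A.2 with $r_n=1$ and Lemma A.3, $u^n$ converges in $C^1_{\rm loc}(D\setminus S)$ to an $(H/t)$-disc $u\in\mathcal C$. Fatou's lemma gives $\mathcal N(u)\le\liminf\mathcal N(u^n)$.

*Step 3: convergence up to the boundary.* We claim that for every $\rho\in(0,1)$
$$
\sup_{\Omega_n(\rho)}\big(|u^n-u|+d\,|\nabla(u^n-u)|\big)\to0,\tag{A.2}
$$
with norms taken in coordinates. By Step 2, it suffices to check this along points $q_n\in\Omega_n(\rho)$ that tend to some $q\in\partial D$.

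The domains of $v^n=u^n(q_n+d(q_n)\,\cdot)$ converge to a half-plane containing $0$. By Step 1, the gradients are locally bounded off a finite set which does not contain $0$. The functions $\operatorname{dist}(v^n,u(q))$ have bounded Dirichlet integrals, and their traces tend to $0$ uniformly on bounded sets. So Lemma A.2 applies, and the limit has the constant trace $u(q)$. By Lemma A.3 the limit is constant. Thus $v^n(0)\to u(q)$ and $\nabla v^n(0)\to0$, which proves the claim.

*Step 4: the case $k=0$.* Here $u^n\to u$ uniformly. Lemma 3.3 and (c₁) give
$$
\mathcal V(u^n)\to\mathcal V(u),\qquad \mathcal D^{\alpha_n}(u^n)\le\mathcal D^{\alpha_n}(u)+o(1)=\mathcal D(u)+o(1).
$$
Hence $u^n\to u$ strongly in $H^1$, and (i) holds.

*Step 5: the case $k\ge1$.* Choose $\rho_n\to0$ so slowly that (A.2) holds with $\rho_n$ and that the radii $r_n^i$ of the discs $B_n^i=B_{\rho_n}(p_n^i)$ satisfy $r_n^i|\nabla u^n(p_n^i)|\to\infty$. For large $n$ these discs are disjoint. On $\partial B_n^i$ the maps $u^n$ are bounded and $r_n^i|\nabla u^n|\to0$ uniformly.

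Fix $i$. Let $q_n$ maximize $\operatorname{dist}(q,\partial B_n^i)|\nabla u^n(q)|$ in $B_n^i$, and put $s_n=|\nabla u^n(q_n)|^{-1}$. Translate $u^n(q_n+s_n\,\cdot)$ so that it vanishes at $0$. Its gradient has norm $1$ at the origin, and at most $2$ on discs that exhaust $\mathbb C$ and correspond to subsets of $B_n^i$. By Lemmas A.2 and A.3(a), the limit is a $(\lambda_iH/t)$-bubble $\omega_i$, with $\lambda_i=\lim s_n^{2(\alpha_n-1)}>0$. Since $s_n\le r_n^i$, it follows that $\mu_n$ is bounded on $\partial B_n^i$.

Write $u^n=(x^n,z^n)$ and apply (3.3) on $B_n^i$, with $x_0$ a value of $x^n$ on $\partial B_n^i$. The boundary term tends to $0$. By (3.1), the contribution of $B_n^i$ to $\mathcal F^{\alpha_n}_{t_n}(u^n)$ therefore equals
$$
\frac{t_n}2\int_{B_n^i}\mu_n|\nabla z^n|^2+o(1)\ \ge\ t\mathcal Z(\omega_i)+o(1).\tag{A.3}
$$
Here we used $\mu_n\ge1$ and the fact that left translations change $z$ by a constant.

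Finally, let $\hat u^n$ be obtained from $u^n$ by replacing its coordinates in each $B_n^i$ by their harmonic extensions. The energy and the volume of $\hat u^n$ in these discs tend to $0$. By (A.2), $\hat u^n\to u$ uniformly and weakly in $H^1$. By Lemma 3.3 and lower semicontinuity, the contribution of $\Omega_n(\rho_n)$ to $\mathcal F^{\alpha_n}_{t_n}(u^n)$ is at least
$$
\mathcal F_t(\hat u^n)+o(1)\ge\mathcal F_t(u)+o(1).
$$
Adding (A.3) over $i$ gives (ii). ∎

## References

1. H. Brezis and J.-M. Coron, Multiple solutions of H-systems and Rellich's conjecture, *Comm. Pure Appl. Math.* 37 (1984), 149–187.
2. P. Caldiroli and R. Musina, Existence of minimal H-bubbles, *Commun. Contemp. Math.* 4 (2002), 177–209.
3. D. R. Cheng and X. Zhou, Existence of constant mean curvature 2-spheres in Riemannian 3-spheres, *Comm. Pure Appl. Math.* 76 (2023), 3374–3436.
4. B. Coskunuzer, Embeddedness of the solutions to the H-Plateau problem, arXiv:1504.00661.
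5. U. Dierkes, S. Hildebrandt and A. J. Tromba, *Regularity of Minimal Surfaces*, Springer, 2010.
6. J. M. Espinar and P. Mira, The isoperimetric problem in the Riemannian Heisenberg 3-space, arXiv:2611.08309.
7. R. Gao and M. Zhu, Existence of disks with prescribed mean curvature and contact angle in arbitrary codimension, arXiv:2609.28410.
8. R. Gulliver, The Plateau problem for surfaces of prescribed mean curvature in a Riemannian manifold, *J. Differential Geom.* 8 (1973), 317–330.
9. E. Heinz and S. Hildebrandt, Some remarks on minimal surfaces in Riemannian manifolds, *Comm. Pure Appl. Math.* 23 (1970), 371–377.
10. S. Hildebrandt, On the Plateau problem for surfaces of constant mean curvature, *Comm. Pure Appl. Math.* 23 (1970), 97–114.
11. S. Hildebrandt and H. Kaul, Two-dimensional variational problems with obstructions, and Plateau's problem for H-surfaces in a Riemannian manifold, *Comm. Pure Appl. Math.* 25 (1972), 187–223.
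12. J. Jost, The Dirichlet problem for harmonic maps from a surface with boundary onto a 2-sphere with nonconstant boundary values, *J. Differential Geom.* 19 (1984), 393–401.
13. H. Kaul, Isoperimetrische Ungleichung und Gauss-Bonnet-Formel für H-Flächen in Riemannschen Mannigfaltigkeiten, *Arch. Rational Mech. Anal.* 45 (1972), 194–221.
14. W. H. Meeks III, P. Mira, J. Pérez and A. Ros, Constant mean curvature spheres in homogeneous three-manifolds, *Invent. Math.* 224 (2021), 147–244.
15. W. H. Meeks III and J. Pérez, Constant mean curvature surfaces in metric Lie groups, *Contemp. Math.* 570 (2012), 25–110.
16. C. B. Morrey, *Multiple Integrals in the Calculus of Variations*, Springer, 1966.
17. J. Qing, Boundary regularity of weakly harmonic maps from surfaces, *J. Funct. Anal.* 114 (1993), 458–466.
18. J. Sacks and K. Uhlenbeck, The existence of minimal immersions of 2-spheres, *Ann. of Math.* 113 (1981), 1–24.
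19. K. Steffen, On the existence of surfaces with prescribed mean curvature and boundary, *Math. Z.* 146 (1976), 113–135.
20. K. Steffen, On the nonuniqueness of surfaces with prescribed constant mean curvature spanning a given contour, *Arch. Rational Mech. Anal.* 94 (1986), 101–122.
21. M. Struwe, Large H-surfaces via the mountain-pass-lemma, *Math. Ann.* 270 (1985), 441–459.
22. M. Struwe, Nonuniqueness in the Plateau problem for surfaces of constant mean curvature, *Arch. Rational Mech. Anal.* 93 (1986), 135–157.
23. M. Struwe, *Variational Methods*, 4th ed., Springer, 2008.
24. M. Toda, Existence and non-existence results of H-surfaces into 3-dimensional Riemannian manifolds, *Comm. Anal. Geom.* 4 (1996), 161–178.
25. H. C. Wente, An existence theorem for surfaces of constant mean curvature, *J. Math. Anal. Appl.* 26 (1969), 318–344.
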